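# Zeros of the semiclassical zeta function and the Laplace spectrum in variable negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed negatively curved manifold, the zeros $s_j$ of the Gutzwiller–Voros zeta function near the positive imaginary axis are, up to finitely many, in bijection with the Laplace eigenvalues $E_j$, and $E_j+s_j^2=O(1)$. The error converges in mean square to an explicit constant. On surfaces, the zeros therefore give almost every eigenvalue to within a vanishing fraction of the mean spacing, and the two sequences have the same spacing statistics.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n=d+1\ge2$ with negative sectional curvature. Let $0=E_1<E_2\le\dots$ be the eigenvalues of the Laplacian $\Delta\geq0$. The semiclassical, or Gutzwiller–Voros, zeta function is
$$Z(s)=\exp\Big(-\sum_\gamma\sum_{k\ge1}\frac{e^{-sk|\gamma|}}{k\,|\det(I-P_\gamma^k)|^{1/2}}\Big).$$
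Here $\gamma$ runs over the primitive closed orbits of the geodesic flow $\varphi_t$, and $P_\gamma$ is the linearized Poincaré map. Gutzwiller and Voros [Gu, V] proposed that the zeros of $Z$ approximate the Laplace spectrum. Faure and Tsujii [FT1, §3.3.1] give this expectation as the physical reason to study $Z$. The obstacle is that it requires interchanging the long-time and high-frequency limits.

### Previous results

For hyperbolic surfaces, Selberg [Se] showed that the nontrivial zeros are given by $E_j+s_j^2=1/4$. Exact correspondences between Ruelle resonances and Laplace eigenvalues hold on rank one locally symmetric spaces [DFG, GHW]; see also [F].

In variable curvature, [FT1] proves that $Z$ is meromorphic and that its zeros in a half-plane $\operatorname{Re}s>-\delta$ satisfy $\operatorname{Re}s\to0$. It also shows that their number in $\lambda\le\operatorname{Im}s\le\lambda+\lambda^\epsilon$ is comparable to $\lambda^{d+\epsilon}$. For smooth weights, [FT2] approximates the transfer operator to leading order by a quantization of the flow, and proves a Weyl law for an isolated first band. See also [CG].

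To my knowledge, no relation between individual zeros and eigenvalues was known outside the locally symmetric case. Whether the zeros resolve the mean level spacing has been debated in physics; see [PS].

### New results

A *characteristic value* of a holomorphic Fredholm family $\mathcal P(s)$ is a point $s_0$ where it is not invertible. Its multiplicity [GS] is the dimension of the space of principal parts at $s_0$ of $\mathcal P(s)^{-1}g(s)$, with $g$ holomorphic.

**Theorem A.** *There are $\delta,\sigma_1,\lambda_0>0$ with the following properties. The series defining $Z$ converges absolutely for $\operatorname{Re}s>\sigma_1$, and $Z$ is holomorphic in*
$$\mathcal S=\{-\delta<\operatorname{Re}s<\sigma_1+1,\ \operatorname{Im}s>\lambda_0\}.$$
*There is a uniformly bounded holomorphic family $V:\mathcal S\to\mathcal L(L^2(M))$ such that the zeros of $Z$ in $\mathcal S$ are exactly, with multiplicities, the characteristic values of*
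$$\mathcal P(s)=\Delta+s^2+V(s):H^2(M)\to L^2(M).$$

Write the volume of the universal cover $\widetilde M$ in polar coordinates about $y$ as $J_y\,dr\,d\omega$, and set
$$q(x,v)=\lim_{t\to\infty}\big(J_y^{1/2}\Delta J_y^{-1/2}\big)(x)\Big|_{y=\exp_x(-tv)}.$$
We will see that the limit is uniform on $SM$. Let $\bar q$ be the Liouville average of $q$. In curvature $-1$, $q\equiv d^2/4$.

**Theorem B.** *The zeros of $Z$ in $\mathcal S$ can be listed with multiplicity as $(s_j)_{j>j_0}$, for some $j_0\in\mathbb Z$, so that the following hold for some $C,\alpha>0$.*

1. *$|E_j+s_j^2|\le C$ for all large $j$. Equivalently, $s_j=i\sqrt{E_j}+O(E_j^{-1/2})$.*
2. *$|\operatorname{Re}s_j|\le C|s_j|^{-1-\alpha}$.*
3. *$\displaystyle\lim_{N\to\infty}\frac1N\sum_{|j_0|<j\le N}|E_j+s_j^2-\bar q|^2=0$.*

No pinching is assumed. Selberg's theorem shows that the order of the error in (1) is optimal.

Put $t_j=\operatorname{Im}s_j$. By (1) and Bérard's theorem [B], the $t_j$ satisfy Weyl's law with remainder $O(\lambda^{n-1}/\log\lambda)$. On a surface the mean spacing of the $E_j$ is the constant $4\pi/\mathrm{Area}(M)$, and (2), (3) and Chebyshev's inequality give the following.

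**Corollary C.** *Let $n=2$. Then $E_j=t_j^2+\bar q+o(1)$ along a set of indices of density one. For each $k$, the vectors $(E_{j+i}-E_j)_{i\le k}$ have a limiting distribution if and only if the vectors $(t_{j+i}^2-t_j^2)_{i\le k}$ do, and the limits agree.*

Thus the random matrix conjecture for the level spacings of a negatively curved surface is equivalent to the same statement for the zeros of $Z$.

### Method

We sum leading-order WKB waves over $\pi_1(M)$ to get an approximate Green function. Its error is a similar sum, weighted by a function of the jets of the wave fronts. The main step (§4) shows that every such weighted sum equals a bounded operator applied to the unweighted sum, plus a source term. The coefficients continue holomorphically across the imaginary axis, although the sums diverge there.

We borrow three ideas: the extension of the flow by front curvatures [CV, GL, FT1], testing on stable-like leaves [GL], and pushing resonant states forward to $M$ [DFG].

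## 2. Jets of wave fronts

Fix $\epsilon_0>0$ much smaller than the injectivity radius. Choose $c>3\kappa>0$ so that the curvature lies in $[-c^2,-9\kappa^2]$, and so that spheres of radius $\ge\epsilon_0/4$ in $\widetilde M$ have principal curvatures in $[3\kappa,c]$. Put $\delta=\kappa/4$.

### The Riccati flow

For $(x,v)\in SM$, let $\mathsf K=-\mathrm{Rm}(\cdot,v)v$ on $v^\perp$. Let $U$ be a complex symmetric endomorphism of $v^\perp\otimes\mathbb C$, extended by $Uv=0$ when needed. Denote by $\Phi_t$ the extension of $\varphi_t$ by the equation $\dot U=-U^2+\mathsf K$. Dots denote covariant derivatives along geodesics.

Since $\dot U=-2c(U-c)-(U-c)^2+\mathsf K-c^2$, the operator norm satisfies
$$\tfrac{d^+}{dt}\|U-c\|\le(c-\|U-c\|)^2-9\kappa^2 .$$
So the bundles over $SM$
$$\mathbb D=\{\|U-c\|\le c-2\kappa\}\subset\mathbb D'=\{\|U-c\|\le c-\kappa\}$$
are forward invariant. There is $T_0\ge1$ such that $\Phi_t\mathbb D'$ lies in a fixed compact subset of the interior of $\mathbb D$ for $t\ge T_0$. On $\mathbb D'$, the Hermitian part of $\hat U=U+\kappa\,v\otimes v$ is at least $\kappa$.

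Fix a large integer $l$ and let
$$\mathcal U=\{U\text{ real}:\operatorname{tr}(U-c)^{2l}<(c-2\kappa)^{2l}\}\subset\mathbb D.$$
This set contains all real $U$ with $3\kappa\le U\le c$. On its smooth boundary, the Schatten $2l$-norm of $U-c$ has derivative at most $4\kappa^2-c^2+d^{1/2l}(c^2-9\kappa^2)<0$. So the flow enters $\mathcal U$ transversally.

### Waves

A *front* is an open set $W\subset\widetilde M$ swept out diffeomorphically by the forward normal rays of a hypersurface, together with the arclength $\phi$ along these rays, up to an additive constant. We put $v=\nabla\phi$ and $U=\nabla^2\phi$, and we require $(x,v,U)\in\mathcal U$.

Fix an integer $m\ge0$. Write $\hat U_{(j)}$ for the action of $\hat U$ as a derivation on $j$-tensors, and set
$$\mathcal T_0=\nabla_v+\tfrac12\operatorname{tr}U,\qquad\mathcal T=\mathcal T_0+\hat U_{(m)}.$$
A *wave* is a front together with a smooth compactly supported $m$-tensor field $A^\circ$ on $W$, called its *source*. Its *amplitude* is the solution of $\mathcal TA=A^\circ$ that vanishes near the beginning of each ray. The main case is $m=0$. The other cases are used only for the auxiliary factors of $Z$ in §6.

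Put $U_j=\nabla^j\phi$ for $j\ge3$ and $A_j=\nabla^jA$ for $j\ge0$. Give $U_j$ weight $j-2$ and $A_j$ weight $j$. Then
$$\nabla_vU_j=-\hat U_{(j)}U_j+P_j,\qquad \mathcal T_0A_j=-\hat U_{(j+m)}A_j+P_j'+(\text{source terms}).\tag{1}$$
The terms have the following form, with coefficients smooth in $(x,v)$:

- $P_j$ is a polynomial in $U,U_3,\dots,U_{j-1}$ of weight $\le j-2$.
- $P'_j$ is a polynomial of weight $\le j$, linear in $A_0,\dots,A_{j-1}$.
- The source terms are linear in $\nabla^iA^\circ$, $i\le j$.

To see this, start from the Riccati and transport equations and apply inductively the commutation formula
$$\nabla_v\nabla S=\nabla\nabla_vS-\nabla_{U\cdot}S+\mathrm{Rm}(v,\cdot)S.$$
This gives (1) with $U$ in place of $\hat U$ on the derivative slots. Next, commuting derivatives and using the preceding equations expresses the contraction of any derivative slot with $v$ through lower jets and source terms. So the terms $\kappa\,v\otimes v$ can be inserted and compensated in the remaining terms.

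### Test functions

Now regard $U_j$ and $A_j$ as free tensor variables. Let $\mathrm{Pol}_k$ be the finite rank bundle of polynomials in them that have weight $\le k$ and are linear in $(A_j)$. Let $\mathcal A_k$ be the space of sections of $\mathrm{Pol}_k$ over $\mathbb D$ that are holomorphic in $U$. We write $|b|_r$ for the $C^r(\mathbb D)$ norm.

For a wave, let $[b]$ be the function on $W$ obtained by substituting its jets into $b$. Let $[b]^\circ$ be the same function with $A^\circ$ in place of $A$.

By the chain rule, $w[b]=[D_wb]$ for each vector field $w$ on $M$, where $D_w:\mathcal A_k\to\mathcal A_{k+1}$ and $|D_wb|_r\le C|b|_{r+1}$. In the same way we define $\Delta b\in\mathcal A_{k+2}$ with $\Delta[b]=[\Delta b]$.

Let $\Psi_t$ be the extension of $\Phi_t$ by
$$\dot U_j=-\hat U_{(j)}U_j+P_j,\qquad\dot A_j=-\hat U_{(j+m)}A_j+P'_j .$$
Let $\mathcal X$ be its generator, and put $b_t=b\circ\Psi_t\in\mathcal A_k$. By (1),
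$$\mathcal T_0[b]=[\mathcal Xb]+[\mathcal Yb]^\circ,\tag{2}$$
where $\mathcal Y$ is a smooth endomorphism of $\mathrm{Pol}_k$. If $m=0$, then $\mathcal XA_0=0$ and $\mathcal YA_0=A_0$. As a section, $b_t=\mathcal J_t(b\circ\Phi_t)$ for a linear cocycle $\mathcal J_t$ on $\mathrm{Pol}_k$.

**Lemma 1.** *Fix $k$, consider the variables of weight $\le k$ over $\mathbb D'$, and let $t\ge0$.*

*(a) Bounded initial data give uniformly bounded trajectories of $\Psi_t$. Hence $\|\mathcal J_t\|_{C^0}\le C$ and $\|\mathcal J_t\|_{C^r}\le Ce^{Ct}$.*

*(b) Two such trajectories over the same geodesic are $O(e^{-\kappa t/2})$ apart. When $m=0$, we assume here that they have the same $A_0$.*

*(c) On $\mathrm{Pol}_k/\mathrm{Pol}_{k-1}$ we have $\|\mathcal J_t\|_{C^r}\le C_{k,r}e^{(C_r-k\kappa/2)t}$, with $C_r$ independent of $k$.*

*Proof.* A difference of Riccati solutions satisfies $(U-U')^{\cdot}=-U(U-U')-(U-U')U'$, so it is $O(e^{-2\kappa t})$. Order the other variables as $U_3,U_4,\dots,A_0,A_1,\dots$. Each obeys a linear equation that contracts at rate at least $\kappa$ and is forced by earlier variables. The only exception is $A_0$ when $m=0$, and it is constant. Induction gives (a) and (b).

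In the lexicographic order of multidegrees, $\mathcal J_t$ is block triangular. A diagonal block of weight $k$ contains at least $k$ tensor slots, each contracting at rate $\kappa$. This gives (c) for $r=0$.

For general $r$, write $\mathcal J_t$ as a product of unit-time factors and apply Leibniz' rule. At most $r$ factors are differentiated. Each of these costs $C_{k,r}e^{C_rt}$, where the exponent comes only from derivatives of $\Phi_t$. The stretches between them obey the bound for $r=0$. ∎

By (a), spheres of radius $\ge1$ in $\widetilde M$ are uniformly smooth.

For $m=0$, let $a_T(x,v)$ be the value of $b_T$ at $U=c$, $A_0=1$, with all other variables zero. For $m\ge1$, put $a_T=0$. By (b), for $T\ge T_0$,
$$\|b_T-a_TA_0\|_{C^0(\mathbb D')}\le Ce^{-\kappa T/2}|b|_1,\qquad \|b_T\|_{C^r(\mathbb D')}\le Ce^{CT}|b|_r.\tag{3}$$
Also by (b), $a_T\circ\varphi_{-T}$ converges uniformly to a function $\sigma(b)$ on $SM$.

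For $m=0$, define $\mathbf q=\Delta A_0\in\mathcal A_2$. On spherical fronts $\mathcal T_0J_y^{-1/2}=0$. Hence (b) shows that the limit defining $q$ exists uniformly, and that $q=\sigma(\mathbf q)$.

## 3. Sums of waves

Fix $\sigma_1>dc+1$; note that $dc$ bounds the volume entropy. For large $\lambda$, put
$$h=\lambda^{-1},\qquad\zeta=s-i\lambda,$$
$$\Omega=\{-\delta<\operatorname{Re}s<\sigma_1+1,\ |\operatorname{Im}s-\lambda|<1\},\qquad\Omega_+=\Omega\cap\{\operatorname{Re}s>\sigma_1\}.$$
We write $\|\cdot\|_\Omega$ and $\|\cdot\|_+$ for suprema of operator norms over $\Omega$ and $\Omega_+$.

An *ensemble* is a measurable family of waves indexed by a finite measure space $Y$, together with a closed separable subspace $\mathcal G\subset L^2(Y)$. The sources may depend holomorphically on $s\in\Omega$. We require that their supports lie in a fixed compact set, and that $\phi$, $A^\circ$ and each of their derivatives be uniformly bounded on these supports.

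Define $F_b(s):\mathcal G\to L^2(M)$ by
$$F_bg(x)=\int_Y\sum_{\gamma\in\pi_1(M)}\big(e^{-s\phi_y}[b]_y\big)(\gamma x)\,g(y)\,dy .$$
By Lemma 1(a), $[b]$ is bounded. So the sum converges on $\Omega_+$, as do its derivatives when $b$ is regular enough.

Define $F_b^\circ$ in the same way using $[b]^\circ$. This sum is finite, so $F_b^\circ$ is holomorphic on all of $\Omega$. Set
$$F_*=F_{A_0}\ \text{ if }m=0,\qquad F_*=0\ \text{ if }m\ge1.$$
The identity $(\Delta+s^2)(e^{-s\phi}f)=e^{-s\phi}(2s\mathcal T_0f+\Delta f)$ and (2) give
$$(\Delta+s^2)F_b=2s\,(F_{\mathcal Xb}+F^\circ_{\mathcal Yb})+F_{\Delta b}.\tag{4}$$

A *leaf* of radius $\varrho\ge0$ is a manifold $\Sigma=\varphi_{-\varrho}(S_z\widetilde M)$. Leaves are uniformly smooth in $S\widetilde M$. They are uniformly transversal to the graphs $\{(x,\nabla\phi)\}$ of fronts. A leaf meets such a graph at most once, since at most one ray of the front passes through $z$.

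A *leaf test function* is a test function defined only over $\Sigma$ and supported in a unit ball of $\Sigma$. For such $b$, define $\ell_b:\mathcal G\to\mathbb C$ by summing $e^{-s\phi}[b]$ over the intersections of $\Sigma$ with all translates of the wave, and then integrating against $g$. Define $\ell^\circ_b$ similarly. Point evaluations of $F_b$ are finite sums of functionals $\ell_{b'}$ with $\varrho=0$.

Put $\tilde b_t=\exp(-\frac12\int_0^t\operatorname{tr}U\circ\Phi_\tau\,d\tau)\,b_t$, which is defined over $\varphi_{-t}\Sigma$. Integrating (2) along rays gives
$$\ell_b=e^{-sT}\ell_{\tilde b_T}+\int_0^Te^{-st}\ell^\circ_{\mathcal Y\tilde b_t}\,dt.\tag{5}$$
Here $\tilde b_t$ is understood to be split into leaf test functions by a uniformly smooth partition of unity. There are at most $Ce^{C_0t}$ pieces, where $C_0$ depends only on $M$.

## 4. The closure theorem

The proof below fixes integers $R$ and $k_1$ depending only on $M$ and $m$. We may take $R$ as large as we wish. An ensemble has *size at most $\beta$* if, for all test functions and leaf test functions of weight $\le k_1$,
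$$\|F_b^\circ\|_\Omega\le\beta|b|_R,\qquad\|\ell_b^\circ\|_\Omega\le h^{-d}\beta|b|_R .$$

**Proposition 2.** *There are $r_1,\lambda_0,C$, independent of the ensemble, with the following property. If $\lambda\ge\lambda_0$, the ensemble has size at most $\beta$, and $b\in\mathcal A_4$ satisfies $|b|_{r_1}\le1$, then*
$$F_b=SF_*+S'\quad\text{on }\Omega_+,$$
*where $S$ and $S'$ are holomorphic on $\Omega$, $\|S\|_\Omega\le C$ and $\|S'\|_\Omega\le C\beta$.*

### Step 0. A seminorm

Fix $\varepsilon,\theta\in(0,1]$. Let $O$ be a bounded holomorphic family on $\Omega_+$ of operators from $\mathcal G$ to $L^2(M)$ or to $\mathbb C$. Set
$$p(O)=\inf\big\{\|S\|_\Omega+\theta\beta^{-1}\|S'\|_\Omega+\varepsilon^{-1}\|O-SF_*-S'\|_+\big\},$$
where the infimum runs over $S,S'$ holomorphic on $\Omega$. We use three properties.

- We have $p\le\varepsilon^{-1}\|\cdot\|_+$. So $p$ is continuous and can be moved inside integrals.
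- If $B$ is holomorphic on $\Omega$, then $p(BO)\le\|B\|_\Omega\,p(O)$. By Cauchy's formula, the bounds below therefore also apply, up to a constant, to test functions depending holomorphically on $s$ in the unit neighbourhood of $\Omega$.
- If $p(O)\le a$ for all $\varepsilon$, then $O=SF_*+S'$ exactly, with $\|S\|_\Omega\le a$ and $\|S'\|_\Omega\le a\beta/\theta$. This follows from Montel's theorem in the weak operator topology.

Let $\mathfrak m(k,r)$ be the supremum of $p(F_b)$ over $b$ of weight $\le k$ with $|b|_r\le1$. Let $\mathfrak n(k,r)$ be the corresponding supremum of $p(\ell_b)$ over all leaves, and $\mathfrak n'(k,r)$ the supremum over leaves of radius $\ge1$. These quantities are finite, which will allow us to absorb terms.

It suffices to prove $\mathfrak m(4,r_1)\le C$. All constants below are independent of $\lambda$, $\varepsilon$, $\theta$ and the ensemble.

Approximate $F_b$ by step functions $\sum_i1_{B_i}F_b(x_i)$ and combine near-optimal decompositions of the values $F_b(x_i)$. This gives
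$$\mathfrak m(k,R)\le C\,\mathfrak n(k,R).\tag{6}$$

### Step 1. Lowering the weight and raising the regularity

We claim that there are $R,k_0$ such that, for all $k\le k_1$ and all $r$,
$$\mathfrak n(k,R)\le C\big(\mathfrak n(k_0,R)+h^{-d}\big),\qquad \mathfrak n(k_0,R)\le C\big(\mathfrak n'(k_0,r)+h^{-d}\big).\tag{7}$$
Choose $R$ with $R\kappa>C_0+\delta$. Let $b$ be a leaf test function with $|b|_R\le1$. For fixed $T$, the integral in (5) has seminorm $O(h^{-d})$.

By Lemma 1(c), the weight $k$ part of $\tilde b_T$ has $C^R$ norm at most $C_ke^{(C'_R-k\kappa/2)T}$, with $C'_R$ independent of $k$. Choose $k_0$ with $k_0\kappa/2>C'_R+C_0+\delta$. For $k>k_0$ and large $T$, (5) yields
$$\mathfrak n(k,R)\le\tfrac12\mathfrak n(k,R)+C\mathfrak n(k-1,R)+Ch^{-d}.$$
The first inequality in (7) follows by induction on $k$.

For the second, let $b$ have weight $\le k_0$. Mollify it along the leaf at scale $\eta$, using orthonormal frames of $v^\perp$. This gives $b=b'+b''$, where $b'$ is smooth along the leaf, $|b''|_R\le C$ and $|b''|_{R-1}\le C\eta$.

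The map $\varphi_T:\varphi_{-T}\Sigma\to\Sigma$ has derivative $O(e^{-\kappa T})$. For $T\ge T_0$, derivatives in $U$ are controlled by Cauchy's estimates. So the only top-order term in the chain rule is the one in which $R$ derivatives along the leaf fall on $b''$. By Lemma 1(a),
$$|\tilde b''_T|_R\le Ce^{-R\kappa T}+C_T\eta,\qquad|\tilde b'_T|_r\le C_{T,\eta,r}.$$
Choose $T$ large and then $\eta$ small. Then (5) gives
$$\mathfrak n(k_0,R)\le\tfrac12\mathfrak n(k_0,R)+C\mathfrak n'(k_0,r)+Ch^{-d},$$
which proves (7).

### Step 2. Recovering leaf sums with a fixed polynomial loss

Put $N=d+R$ and $k'=k_0+2N+2$. We claim that, for $r\ge R$,
$$\mathfrak n'(k_0,r+2N+2)\le Ch^{-d-2}\,\mathfrak m(k',r)+Ch\,\mathfrak n(k',R).\tag{8}$$
The proof is a form of stationary phase whose remainder involves only finitely many jets.

A leaf of radius $\ge1$ consists of the inward normals $\nu$ to a sphere. After a partition of unity, we work in a small chart $w\mapsto x(w)$ of this sphere. Extend the leaf test function to $v$ near $\nu$, with a cutoff.

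The gradient and Hessian of $\phi\circ x$ are functions of the jet:
$$\xi_i=\langle v,\partial_i\rangle,\qquad\mathsf H_{ij}=U(\partial_i,\partial_j)+\langle v,\nabla_{\partial_i}\partial_j\rangle .$$
On the support, $\xi=0$ exactly when $v=\nu$. Since the sphere is convex, $\operatorname{Re}\mathsf H\ge c_1>0$ there.

For $\mu\ge0$, the numerical range of $s+\mu\mathsf H$ has imaginary part at least $\lambda-C-C\mu$ and real part at least $c_1\mu-C$. So, for large $\lambda$, we may define
$$B=(s+\mu\mathsf H)^{-1},\qquad\omega=\exp\big(\tfrac12\operatorname{tr}\log(s+\mu\mathsf H)\big).$$
The matrix $B$ and its derivatives in $(w,v,U)$ are $O((\lambda+\mu)^{-1})$. The derivatives of $\log\omega$ in these variables are $O(1)$. Put
$$I_\mu(a)=\int F_{e^{-\mu|\xi|^2/2}\omega a}(x(w))\,dw .$$

Along a wave, $e=\exp(-s\phi-\mu|\xi|^2/2)$ satisfies $\xi_ie=-B_{ij}\partial_je$. Two integrations by parts give
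$$\int|\xi|^2ef\,dw=\int e\,\big[\operatorname{tr}(B\mathsf H)f+\partial_k\big(B_{ik}\partial_j(B_{ij}f)\big)\big]dw .$$
Since $\partial_\mu\omega=\frac12\operatorname{tr}(B\mathsf H)\,\omega$, the trace terms cancel when we differentiate in $\mu$:
$$\partial_\mu I_\mu(a)=I_\mu(L_\mu a),\qquad L_\mu a=-\tfrac12\omega^{-1}D_k\big(B_{ik}D_j(B_{ij}\omega a)\big).$$
The operator $L_\mu$ raises weight by at most 2, and $|L_\mu a|_r\le C(\lambda+\mu)^{-2}|a|_{r+2}$.

Given $b$ with $|b|_{r+2N+2}\le1$, define
$$a^0=(2\pi)^{-d/2}(\det\mathsf H)^{1/2}b,\qquad a^{j+1}_\mu=\int_\mu^\infty L_{\mu'}a^j_{\mu'}\,d\mu',\qquad a_\mu=\sum_{j=0}^Na^j_\mu .$$
Then $a_\mu^j=O((\lambda+\mu)^{-j})$ and $\frac{d}{d\mu}I_\mu(a_\mu)=I_\mu(L_\mu a^N_\mu)$.

For a single translate of a single wave, Laplace's method shows that the contribution to $I_\mu(a_\mu)$ tends to the contribution to $\ell_b$ as $\mu\to\infty$. Integrate in $\mu$ for each such translate and then sum; the sum converges absolutely. We get
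$$\ell_b=I_0(a_0)+\int_0^\infty I_\mu(L_\mu a_\mu^N)\,d\mu .$$

Bounding point evaluations by leaves of radius zero gives $p(I_\mu(a))\le C(\lambda+\mu)^N|a|_R\,\mathfrak n(k',R)$. Since $|L_\mu a^N_\mu|_R\le C(\lambda+\mu)^{-N-2}$, the integral contributes at most $Ch\,\mathfrak n(k',R)$.

Finally, $I_0(a_0)=s^{d/2}\int F_{a_0}(x(w))\,dw$. By the trace theorem, this is $s^{d/2}$ times a bounded functional on $L^2(M)$ applied to $(\Delta+1)F_{a_0}$. Here $a_0$ is extended off the sphere with a cutoff. Direct differentiation gives $(\Delta+1)F_{a_0}=h^{-2}F_{a'}$, with $a'$ of weight $\le k'$ and $|a'|_r\le C$. This proves (8).

### Step 3. Gaining a power of $h$

Let
$$\Theta=\frac{\Delta-\lambda^2}{2i\lambda},\qquad\mathcal W_t=e^{-t(\Theta+\zeta)}.$$
Since $\Theta$ is skew-adjoint, $\|\mathcal W_t\|_\Omega\le e^{\delta t}$ for $t\ge0$. Fix $k$ and $r\ge R$. Let $r'$ be large in terms of $r$ and $n$, and let $b\in\mathcal A_k$ satisfy $|b|_{r'}\le1$.

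*Propagation.* Equation (4) reads
$$(\Theta+\zeta)F_b-F_{\mathcal Xb}=\frac{s}{i\lambda}F^\circ_{\mathcal Yb}+\frac h{2i}\big(F_{\Delta b}+2\zeta F_{\mathcal Xb}-\zeta^2F_b\big).$$
Apply this to $b_t$ and integrate $\frac d{dt}(\mathcal W_tF_{b_t})$. We obtain
$$p(F_b-\mathcal W_TF_{b_T})\le Ce^{CT}\big(\theta+h\,\mathfrak m(k+2,r)\big).\tag{9}$$

*Multiplication by a function on $SM$.* Suppose that $b$ is supported over a chart of $M$. Let $\xi\in\mathbb R^n$ now denote the coordinates of the covector dual to $v$. Then $\partial_jF_b=-sF_{\xi_jb}+F_{D_jb}$. For $\eta\in\mathbb R^n$, differentiating $F_{e^{it\eta\cdot\xi}b}(x+(t-1)h\eta)$ in $t$ gives
$$F_{e^{i\eta\cdot\xi}b}(x)-F_b(x-h\eta)=h\int_0^1F_{\eta\cdot(D-\zeta\xi)(e^{it\eta\cdot\xi}b)}\big(x+(t-1)h\eta\big)\,dt .$$
The test function on the right has $C^r$ norm $O(\langle\eta\rangle^{r+2})$.

Extend $a\in C^{r'}(SM)$ to $T^*M$ with a fixed radial cutoff, and write $a=\int\hat a(x,\eta)e^{i\eta\cdot\xi}d\eta$ in charts. Integrating the last identity against $\hat a$ and using a partition of unity, we get for general $b$
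$$p\big(F_{ab}-\mathrm{Op}(a)F_b\big)\le Ch\|a\|_{C^{r'}}\,\mathfrak m(k+1,r).\tag{10}$$
Here $\mathrm{Op}(a)$ is a semiclassical pseudodifferential operator with principal symbol $a(x,-\xi)$. Changing it by $O(h\|a\|_{C^{r'}})$, we make it self-adjoint for real $a$. The standard $L^2$ bound [Z, §4.5] is
$$\|\mathrm{Op}(a)\|\le C\|a\|_{C^0}+Ch^{1/2}\|a\|_{C^{r'}}.\tag{11}$$

*Contraction.* Let $T\ge T_0$. In local orthonormal frames, expand $b_T-a_TA_0$ in homogeneous polynomials of $U-c$. The dimensions of these polynomial spaces grow polynomially in the degree, and the radius of $\mathbb D'$ exceeds that of $\mathbb D$. So Cauchy's estimates and (3) give
$$b_T=a_TA_0+\sum_if_ie_i,\qquad e_i\in\mathcal A_k,\quad|e_i|_{r'}\le1,$$
where the functions $f_i$ on $SM$ satisfy
$$\sum_i\|f_i\|_{C^0}\le Ce^{-\kappa T/2},\qquad\sum_i\|f_i\|_{C^{r'}}\le Ce^{CT}.$$
Apply (10) and (11) to each term, and use (9) and $\delta=\kappa/4$:
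$$p\big(F_b-\mathcal W_T\mathrm{Op}(a_T)F_*\big)\le C\big(e^{-\kappa T/4}+h^{1/2}e^{CT}\big)\mathfrak m(k,r')+Ce^{CT}\big(\theta+h\,\mathfrak m(k+2,r)\big).\tag{12}$$

The constants and $r'$ do not depend on $T$. Fix $T$ large and then take $h$ small. Taking the supremum over $b$ and absorbing gives $\mathfrak m(k,r')\le C+Ch\,\mathfrak m(k+2,r)$. By iteration, for each $k$ and $i$ with $k+2i\le k_1$ there is $r\ge R$ such that
$$\mathfrak m(k,r)\le C+Ch^i\,\mathfrak m(k+2i,R).\tag{13}$$

### Step 4. Closing the estimates

Let $k_1=k'+2(d+3)$ and $\mathfrak n=\mathfrak n(k_0,R)$. By (13), (6) and (7), there is $r_1$ with
$$\mathfrak m(k',r_1)\le C+Ch^{d+3}\mathfrak n.$$
Then (7) and (8) give $\mathfrak n\le Ch^{-d-2}+Ch\,\mathfrak n$. Hence $\mathfrak n\le Ch^{-d-2}$ for small $h$, and so $\mathfrak m(k',r_1)\le C$. Since $k'\ge4$, taking $\theta=1$ proves Proposition 2. ∎

For $b=\mathbf q$, the coefficient $S$ can be taken almost self-adjoint.

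**Proposition 3.** *Let $m=0$. There are $\alpha\in(0,\frac12)$ and $C$ with the following property. For each real $a\in C^\infty(SM)$ there are self-adjoint operators $Q_\lambda$ such that*
$$\limsup_{\lambda\to\infty}\|Q_\lambda-\mathrm{Op}(a)\|\le C\|q-a\|_{C^0}$$
*and $F_{\mathbf q}=(Q_\lambda+\mathcal E)F_*+S'$, where $\mathcal E,S'$ are holomorphic on $\Omega$, $\|\mathcal E\|_\Omega=O(h^\alpha)$ and $\|S'\|_\Omega=O(h^{-1/2}\beta)$.*

*Proof.* Take $\theta=h^{1/2}$ and $b=\mathbf q-aA_0$. Let $T=\alpha_1\log\lambda$, with $\alpha_1>0$ small and independent of $a$. Apply (12) with $k=2$ and $r=r_1$. Both factors $\mathfrak m$ are now bounded, so
$$p\big(F_b-\mathcal W_T\mathrm{Op}(a_T)F_*\big)=O(h^\alpha).$$

We have $\mathcal W_T\mathrm{Op}(a_T)=Q'\mathcal W_T$, where $Q'=e^{-T\Theta}\mathrm{Op}(a_T)e^{T\Theta}$. The operator $Q'$ is self-adjoint because $a_T$ is real. By (11) and $\sigma(b)=q-a$, it satisfies $\|Q'\|\le C\|q-a\|_{C^0}+o(1)$.

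Applying (9) and (10) to $A_0$ gives $p(F_*-\mathcal W_TF_*)=O(h^\alpha)$ and $p(F_{aA_0}-\mathrm{Op}(a)F_*)=O(h)$. Take $Q_\lambda=\mathrm{Op}(a)+Q'$. ∎

## 5. Construction of $V(s)$

In this section $m=0$. Choose $\rho\in C_c^\infty((\epsilon_0,2\epsilon_0))$ with integral 1, and set
$$\Xi(s)=\int\rho(t)e^{-ts}e^{it\sqrt\Delta}\,dt .$$
We use the short-time wave parametrix [So, Lemma 5.1.3 and its proof]. For bounded $\operatorname{Re}s$ and $\operatorname{Im}s\to+\infty$, the kernel of $\Xi(s)$ is
$$s^{d/2}e^{-s\,d(x,y)}A^\circ_y(x;s)+O_{C^\infty}(|s|^{-\infty}).$$
The amplitude $A^\circ$ is bounded in $C^\infty(M\times M)$ and supported in $\epsilon_0/2\le d(x,y)\le3\epsilon_0$. We define it to be $s^{-d/2}e^{s\,d(x,y)}$ times the exact kernel times a fixed cutoff, so that it is holomorphic in $s$.

The *point ensemble* consists of the fronts $\phi_y=d(\cdot,y)$ with these sources. Here $y$ ranges over a fundamental domain and $\mathcal G=L^2(M)$.

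The mixed Hessian of $d(x,y)$ has rank $d$. So the $L^2$ bound for oscillatory integrals [So, §2.1] gives $\|F_b^\circ\|_\Omega\le Ch^{d/2}|b|_R$ for large $R$. Clearly $\|\ell^\circ_b\|_\Omega\le C|b|_0$. Thus the point ensemble has size $O(h^{d/2})$.

Define
$$G_0=(I-\Xi)(\Delta+s^2)^{-1},\qquad G=G_0+\tfrac12s^{d/2-1}F_* .$$
The function $(1-\int\rho(t)e^{-tu}dt)/u$ is entire and bounded for $\operatorname{Re}u\ge-\delta$. By the spectral theorem, $G_0:L^2\to H^2$ is therefore holomorphic on $\Omega$, and its norm on $L^2$ is $O(h)$.

By (4), on $\Omega_+$,
$$(\Delta+s^2)G=I+\tfrac12s^{d/2-1}F_{\mathbf q}+O(h^\infty).$$
Any decomposition $F_{\mathbf q}=SF_*+S'$ now gives
$$(\Delta+s^2-S)\,G=I-SG_0+\tfrac12s^{d/2-1}S'+O(h^\infty),\tag{14}$$
and the right side is holomorphic on all of $\Omega$.

With the decomposition from Proposition 2, the right side is $I+O(h)$. Also $\Delta+s^2-S$ is invertible on $\Omega_+$. So $G^{-1}$ extends holomorphically to $\Omega$ as
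$$G^{-1}=(I+O(h))(\Delta+s^2-S).$$
The family $G$ does not depend on $\lambda$, so these extensions agree on overlaps. They define $G^{-1}$ on $\mathcal S$.

Put $s_+=s+1+\delta$ and
$$K(s)=\big(G^{-1}-\Delta-s^2\big)(\Delta+s_+^2)^{-1}.$$
Since $\|(\Delta+s_+^2)^{-1}\|=O(h)$ and $s_+^2-s^2=O(\lambda)$, we have $\|K\|=O(h)$. After increasing $\lambda_0$,
$$G^{-1}=(I+K)\,\mathcal P,\qquad\mathcal P=\Delta+s^2+V,\qquad V=(s_+^2-s^2)(I+K)^{-1}K .$$
The family $V$ is holomorphic and uniformly bounded on $\mathcal S$.

Now use the decomposition from Proposition 3 in (14) instead. This gives, on $\Omega$,
$$\mathcal P(s)=\big(I+O(h^{1/2})\big)\big(\Delta-Q_\lambda+s^2+O(h^\alpha)\big).\tag{15}$$

The same family $\mathcal P$ governs every ensemble.

**Lemma 4.** *Consider any scalar ensemble of size at most $\beta$. Then $\mathcal PF_*$ extends holomorphically to $\Omega$, with $\|\mathcal PF_*\|_\Omega\le C\lambda\beta$.*

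*Proof.* Multiply its sources by $h^{d/2}/\beta$, and take the disjoint union with the point ensemble. The union has size $O(h^{d/2})$, so Proposition 2 gives one family $S$ that works for both parts.

On the point ensemble, (14) shows that $\Delta+s^2-S=(I+O(h))\mathcal P$. On the other part, (4) gives $(\Delta+s^2-S)F_*=2sF^\circ_{A_0}+S'$. Undoing the scaling proves the lemma. ∎

## 6. Proof of Theorem A

Over $\mathcal U$, consider the bundles
$$E_{k,l}=\Lambda^k(v^\perp)\otimes\Lambda^l(\mathrm{Sym}^2v^\perp)\subset TM^{\otimes m},\qquad m=k+2l.$$
Let $\mathcal L^t$ push $E_{k,l}$-valued densities forward by $\Phi_t$, with fibre transport $\dot a=(\frac12\operatorname{tr}U-U_{(m)})a$. Put $\mathbf R(s)=\int_0^\infty e^{-st}\mathcal L^t\,dt$.

The flow is transversal to $\partial\mathcal U$. By Lemma 1(b), the attractor $\bigcap_{t\ge0}\Phi_t\overline{\mathcal U}$ is a graph over $SM$. It is hyperbolic, because $\varphi_t$ is Anosov and the fibres are contracted. So the theorems of Dyatlov and Guillarmou [DG, Theorems 1, 2 and 4] apply. They give two statements.

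- The resolvent $\mathbf R(s):C_c^\infty\to\mathcal D'$ continues meromorphically to $\mathbb C$. Its principal part at $s_0$ is the finite sum $\sum_{j\ge1}(\mathbf A-s_0)^{j-1}\Pi\,(s-s_0)^{-j}$. Here $\mathbf A$ generates $\mathcal L^t$, and $\Pi$ is a finite rank operator commuting with $\mathbf A$, whose range is supported on the attractor.
- Let $\tau_\gamma$ be the fibre transport and $\widetilde P_\gamma$ the forward Poincaré map of $\Phi_t$ around $\gamma$. The function
$$\sum_\gamma\sum_{j\ge1}\frac{|\gamma|\,e^{-sj|\gamma|}\operatorname{tr}\tau_\gamma^j}{|\det(I-\widetilde P_\gamma^j)|}$$
continues meromorphically, with simple poles and with residue $\operatorname{rank}\Pi$ at $s_0$. The forward map appears because we act on densities.

Let $L$ be the holonomy of $\dot a=-Ua$ on $v^\perp$ around a closed orbit, possibly repeated. Its eigenvalues lie in the open unit disc. We have
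$$|\det(I-P)|=|\det L|^{-1}\det(I-L)^2,$$
$$|\det(I-\widetilde P)|=|\det(I-P)|\,\det(I-\mathrm{Sym}^2L),$$
$$\tau=|\det L|^{-1/2}\,\Lambda^kL\otimes\Lambda^l\mathrm{Sym}^2L.$$
Hence $\sum_{k,l}(-1)^{k+l}\operatorname{tr}\tau/|\det(I-\widetilde P)|=|\det(I-P)|^{-1/2}$. Comparing with $Z'/Z$, we find
$$\operatorname{ord}_{s_0}Z=\sum_{k,l}(-1)^{k+l}\operatorname{rank}\Pi_{k,l}.\tag{16}$$
Fix $s_0\in\mathcal S$ and take $\lambda=\operatorname{Im}s_0$.

**Smooth data are superpositions of waves.** For a front, let $\iota(x)=(x,\nabla\phi,\nabla^2\phi)\in\mathcal U$. Since $\operatorname{div}v=\operatorname{tr}U$, we have $\mathbf A\,\iota_*(a\,dx)=-\iota_*(\mathcal Ta\,dx)$. So on $\Omega_+$,
$$\mathbf R(s)\,\iota_*(e^{-s\phi}A^\circ dx)=\iota_*(e^{-s\phi}A\,dx).\tag{17}$$

Every point of $\mathcal U$ is the jet of a front at some point $x_0$. Indeed, the outward normal rays of a small strictly convex hypersurface do not meet, by convexity of the distance function on $\widetilde M$.

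Write the level set of a front through $x_0$ as a graph, and add small linear and quadratic polynomials to it. This embeds the front, locally, in a family $\phi_y$ for which $(x,y)\mapsto\iota_y(x)$ is a local diffeomorphism.

By a partition of unity, every smooth compactly supported density $f$ is therefore of the form $\int\iota_{y*}(e^{-s\phi_y}A_y^\circ dx)\,dy$ for some ensemble. With $\pi:\mathcal U\to M$ the projection, (17) gives
$$\pi_*\big(b\cdot\mathbf R(s)f\big)=F_b1\qquad(b\in\mathcal A_0).\tag{18}$$
The smooth elements of $\mathcal A_0$ include all polynomials in $U$, so they are dense in $C^\infty$. As $\Pi f$ has compact support, $\Pi f=0$ whenever all the $F_b1$ are holomorphic at $s_0$.

**The case $(k,l)\ne(0,0)$.** Here $m\ge1$ and $F_*=0$. By Proposition 2, each $F_b$ is holomorphic on $\Omega$. So $\Pi_{k,l}=0$.

**The case $(k,l)=(0,0)$.** Let $\mathscr R$ be the space of principal parts at $s_0$ of $\mathbf R(s)f$. It has dimension $\operatorname{rank}\Pi_{0,0}$, and it does not change if $f$ is allowed to depend holomorphically on $s$. Let $\mathscr K$ be the space of principal parts of $\mathcal P^{-1}g$, with $g$ holomorphic.

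By (18) and Lemma 4, $\pi_*$ maps $\mathscr R$ into $\mathscr K$. This map is injective. Indeed, if $F_*1$ is holomorphic at $s_0$, then so is each $F_b1$ by Proposition 2, and thus $\Pi f=0$.

For surjectivity, we first show that the principal part of $F_*$ for any single wave lies in $\pi_*\mathscr R$. By a partition of unity we may assume that its source has small support. Embed its front in a family $\phi_y$ as above, keeping the source fixed, and write $F_*^y$ for the sum of the wave $y$.

Consider the ensemble consisting of the two waves $y,y'$, with $\mathcal G=\mathbb C(1,-1)$. Its size tends to zero as $y'\to y$, because test functions with $|b|_R\le1$ are equi-Lipschitz and leaves are uniformly transversal to fronts. By Lemma 4, the principal part of $F_*^y$ is therefore continuous in $y$.

Averages of $F_*^y$ against smooth compactly supported functions of $y$ come from smooth densities on $\mathcal U$. Their principal parts lie in the finite-dimensional space $\pi_*\mathscr R$. By continuity, so does the principal part of each $F_*^y$.

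Finally, $\mathscr K$ is also the space of principal parts of $Gg$. Up to the holomorphic term $G_0g$, the function $Gg$ is an integral of single-wave sums. Lemma 4 bounds their continuations uniformly, so principal parts may be taken under the integral. Hence $\mathscr K=\pi_*\mathscr R$.

By (16), $\operatorname{ord}_{s_0}Z=\dim\mathscr K$. This proves Theorem A. ∎

## 7. Proof of Theorem B

Use the variable $z=-s^2$, so that $\mathcal P=\Delta-z+V$. All characteristic values satisfy $|\operatorname{Im}z|\le\sup\|V\|$.

Fix a real $a\in C^\infty(SM)$ with $\|q-a\|_{C^0}\le\epsilon\le1$. Put $H=\Delta-Q_\lambda$ and $\eta=h^{\alpha/2}$. By (15), for $s\in\Omega$,
$$\|(\mathcal P-(H-z))f\|\le C\eta^2\big(\|f\|+\|(H-z)f\|\big).\tag{19}$$
If $\mathcal Pf=0$, then $\|(H-z)f\|\le C\eta^2\|f\|$. Since $H$ is self-adjoint, $|\operatorname{Im}z|\le Ch^\alpha$. This proves part (2).

### Counting

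We use the artificial gap method of Markus and Matsaev [MM]. Write $N_H(x)$ for the number of eigenvalues of $H$ below $x$. Fix $L$ much larger than $\sup\|V\|$ and $\limsup\|Q_\lambda\|$.

Consider a path of invertible operators of the form identity plus compact, whose endpoints are at distance less than 1 from $I$. Closing it by a segment defines an integer winding number. This number is additive under products when the endpoints are close to $I$.

For generic large $x$, let $w(x)$ be the winding number of $\mathcal P(\Delta-z)^{-1}$ along $z=x+iy$, $-L\le y\le L$. This family is close to $I$ on the lines $\operatorname{Im}z=\pm L$. Fix a large generic $x_0$. By the argument principle [GS],
$$N(x):=N_\Delta(x)+w(x)$$
equals a fixed integer plus the number of characteristic values with $x_0<\operatorname{Re}z<x$.

Label the characteristic values $z_j=-s_j^2$ by increasing real part, so that $N(x)=\max\{j:\operatorname{Re}z_j<x\}$ for large $x$. This labelling does not depend on $\lambda$ or $a$.

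We claim that, for generic $x$ with $|\sqrt x-\lambda|\le3/4$,
$$|N(x)-N_H(x)|\le C_1\big(N_H(x+4\eta)-N_H(x-4\eta)\big).\tag{20}$$

Let $\Pi$ be the spectral projector of $H$ on $(x-4\eta,x+4\eta)$, and let $\nu$ be its rank. Put $H_1=H+8\eta\Pi$ and $\mathcal P_1=\mathcal P+8\eta\Pi$. Then $H_1$ has no spectrum in that interval. For $|\operatorname{Re}z-x|\le3\eta$ and $|\operatorname{Im}z|\le L$, (19) gives
$$\mathcal P_1(H_1-z)^{-1}=I+O(\eta),\qquad\|\mathcal P_1^{-1}\|\le\frac2{\max(\eta,|\operatorname{Im}z|)}.$$
Now factor
$$\mathcal P(\Delta-z)^{-1}=\big[\mathcal P\mathcal P_1^{-1}\big]\,\big[\mathcal P_1(H_1-z)^{-1}\big]\,\big[(H_1-z)(\Delta-z)^{-1}\big].$$
The second factor has winding number zero. The third has winding number $N_{H_1}(x)-N_\Delta(x)$, and $|N_{H_1}(x)-N_H(x)|\le\nu$.

The first factor is $I-8\eta\Pi\mathcal P_1^{-1}$. Its determinant $D(z)$ satisfies $|D|\le17^\nu$. For $|\operatorname{Im}z|\ge40\eta$ this factor is within $1/2$ of $I$, so $|D|\ge2^{-\nu}$ there. Up to $O(\nu)$, its winding number is thus given by the change of $\arg D(x+iy)$ over $|y|\le40\eta$.

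Multiply $D$ by a unimodular constant so that $D(x+40i\eta)>0$. Apply Jensen's inequality to the holomorphic extension of $y\mapsto\operatorname{Re}D(x+iy)$ on the rectangle $|\operatorname{Re}y|<50\eta$, $|\operatorname{Im}y|<3\eta$, whose shape is fixed. It shows that this function has $O(\nu)$ zeros on the segment. So the change of argument is $O(\nu)$, and (20) follows.

### Individual zeros

Let $\eta'=4\eta i_*$, where $i_*=\lceil C_2\log\lambda\rceil$ and $C_2$ is large. We claim that, for generic $x$ with $|\sqrt x-\lambda|\le2/3$,
$$N_H(x-\eta')\le N(x)\le N_H(x+\eta').\tag{21}$$

Suppose the left inequality fails. Put $x_i=x-\eta'+4\eta i$ and $u_i=N_H(x_i)-N(x)\ge1$. For $1\le i<i_*$, monotonicity of $N$ and (20) give
$$u_{i-1}\le u_i\le N_H(x_i)-N(x_i)\le C_1(u_{i+1}-u_{i-1}).$$
So $u_i$ grows exponentially in $i$. For large $C_2$ this contradicts the bound $u_{i_*}=O(\lambda^n)$, which follows from Weyl's law and (20). The right inequality is proved in the same way, with $u_i=N(x)-N_H(x+\eta'-4\eta i)$.

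Let $\mathcal I_\lambda=\{j:|\sqrt{E_j}-\lambda|\le1/2\}$, and let $\mu_j(\cdot)$ denote the $j$-th eigenvalue. By min–max, $|\mu_j(H)-E_j|\le\|Q_\lambda\|$. Together, (21) and part (2) give
$$z_j=\mu_j(\Delta-Q_\lambda)+O(h^{\alpha/2}\log\lambda)\qquad(j\in\mathcal I_\lambda).\tag{22}$$
This proves part (1).

### The mean square

Put $B=\mathrm{Op}(a)-\bar a$, where $\bar a$ is the Liouville average of $a$. By (22), Proposition 3 and min–max,
$$|E_j+s_j^2-\bar q|\le|E_j-\mu_j(\Delta-B)|+C\epsilon+o(1)\qquad(j\in\mathcal I_\lambda).$$
We have $\#\mathcal I_\lambda=O(\lambda^d)$. By summing over integers $\lambda$ and then letting $\epsilon\to0$, it suffices to prove
$$\sum_{j\in\mathcal I_\lambda}|\mu_j(\Delta-B)-E_j|^2=o(\lambda^d).\tag{23}$$

For almost every $\tau\in[0,1]$, there is an orthonormal eigenbasis $(\psi_j)$ of $\Delta-\tau B$ with
$$\partial_\tau\mu_j(\Delta-\tau B)=-\langle B\psi_j,\psi_j\rangle.$$
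These vectors satisfy $\|(\Delta-E_j)\psi_j\|\le C$. Let $\Pi_\lambda$ be the spectral projector on $|\sqrt\Delta-\lambda|\le1$. For $j\in\mathcal I_\lambda$, it follows that $\psi_j=\Pi_\lambda\psi_j+O(h)$, and that $e^{t\Theta}\psi_j$ is a unimodular multiple of $\psi_j$ up to $O(ht)$.

Put $B_T=\frac1T\int_0^Te^{-t\Theta}Be^{t\Theta}dt$. For fixed $T$, uniformly in $\tau$,
$$\sum_{j\in\mathcal I_\lambda}|\langle B\psi_j,\psi_j\rangle|^2\le2\|B_T\Pi_\lambda\|_{\mathrm{HS}}^2+o(\lambda^d).$$
Egorov's theorem [Z] and the local Weyl law [H, §29.1] give
$$\limsup_{\lambda\to\infty}\lambda^{-d}\|B_T\Pi_\lambda\|^2_{\mathrm{HS}}\le C\Big\|\frac1T\int_0^Ta\circ\varphi_t\,dt-\bar a\Big\|^2_{L^2(SM)},$$
with $C$ independent of $T$. The right side tends to zero as $T\to\infty$, because the geodesic flow is ergodic. Integrating in $\tau$ proves (23), and hence part (3). ∎
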